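\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\MB}{$\mathcal R$-\textsc{Multi-Bribery}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Voting and Bribing in Near-Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the \MB{} problem of Knop, Kouteck\'y and Mnich with $m$ candidates. We give randomized algorithms that are near-linear in the number of voters. Their dependence on $m$ is $m^{O(m)}$ for natural scoring protocols, maximin, Bucklin, fallback and SP-AV, and $m^{O(m^2)}$ for C1 rules and the Kemeny rule. The best earlier bounds were $m^{O(m^2)}$ for scoring protocols, $m^{O(m^4)}$ for C1 rules, and double-exponential for Kemeny. Under the Satisfiability Hypothesis, both new exponents are optimal up to a factor $m^{o(1)}$.

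The main tool is an algorithm for multiple-choice integer programs in dimension $d$ with coefficients at most $\Delta$, whose parameter dependence is $(d\Delta)^{O(d)}$. It also solves integer programs with $d$ equations and bounded variables with this dependence. This refutes the ILP Hypothesis of Rohwedder and W\k{e}grzycki for randomized algorithms.
\end{abstract}

\section{Introduction}
An election consists of a set $C$ of $m$ candidates and a set $V$ of $n$ voters who rank them, and a voting rule $\R$ determines its winners. In a bribery problem we may pay voters to change their ballots, and we seek the cheapest way to make a designated candidate $c^\star$ win.

\paragraph{\MB.}
Knop, Kouteck\'y and Mnich~\cite{KKM18} combined swaps, changes of approval counts, and the addition and deletion of voters into one problem, with individual prices for every voter. It contains \textsc{Swap Bribery}, \textsc{Shift Bribery}, \textsc{\$Bribery}, \textsc{Manipulation}, control by voters, \textsc{Dodgson Score} and \textsc{Young Score}. Their main theorem solves it in time $m^{O(m^6)}n^{O(1)}$ for many rules, and in time double-exponential in $m$ for the Kemeny rule. They asked for matching upper and lower bounds. Their combinatorial $n$-fold algorithm~\cite{KKM20} improves the dependence for \textsc{Swap Bribery} to $m^{O(m^2)}$ for scoring protocols and $m^{O(m^4)}$ for C1 rules.

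These exponents are the squares of the number $d$ of quantities that the rule adds up, namely $m$ scores or about $m^2$ pairwise counts. The same square appears in the $(d\Delta)^{O(d^2)}$ algorithm of Eisenbrand and Weismantel~\cite{EW} for integer programs with $d$ equations, coefficients at most $\Delta$, and bounded variables. The \emph{ILP Hypothesis}~\cite{RW} asserts that such programs cannot be solved in time $2^{O(d^{2-\varepsilon})}$ times a polynomial, even for constant $\Delta$.

\subsection{Our Contribution}
We remove the square. Below, $w_{\max}\ge 2$ bounds the absolute values of all finite costs, and $|I|$ is the input length.

\begin{theorem}\label{thm:main}
\MB{} can be solved by a randomized algorithm, with success probability at least $2/3$, in time
\begin{itemize}
\item $2^{O(m\log m)}\cdot n\log^{O(1)}(nw_{\max})$ if $\R$ is a natural scoring protocol, maximin, Bucklin, fallback or SP-AV;
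\item $2^{O(m^2\log m)}\cdot n\log^{O(1)}(nw_{\max})$ if $\R$ is a C1 rule or the Kemeny rule.
\end{itemize}
\end{theorem}

Preprints of October 2026 refute the Exponential Time Hypothesis (see~\cite{MIT}). We therefore base lower bounds on the \emph{Satisfiability Hypothesis} (SH)~\cite{SH,MIT}, taken here for randomized algorithms. It says that for no $\varepsilon>0$ can 3-SAT formulas of size $N$ be decided in time $2^{O(N^{1-\varepsilon})}$.

\begin{theorem}\label{thm:lower}
Assume SH and let $\varepsilon>0$. Then \MB{} cannot be solved in time $2^{O(m^{1-\varepsilon})}|I|^{O(1)}$ for Borda, maximin, fallback or SP-AV, nor in time $2^{O(m^{2-\varepsilon})}|I|^{O(1)}$ for Copeland$^\alpha$ or Kemeny.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{lllll}
\toprule
rule & \cite{KKM18} & \cite{KKM20}, swaps only & new result & excluded by SH\\
\midrule
natural scoring protocols & $m^{O(m^6)}$ & $m^{O(m^2)}$ & $m^{O(m)}$ & $2^{m^{1-\varepsilon}}$ (Borda)\\
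maximin, fallback, SP-AV & $m^{O(m^6)}$ & & $m^{O(m)}$ & $2^{m^{1-\varepsilon}}$\\
Bucklin & $m^{O(m^6)}$ & & $m^{O(m)}$ & \\
C1 rules & $m^{O(m^6)}$ & $m^{O(m^4)}$ & $m^{O(m^2)}$ & $2^{m^{2-\varepsilon}}$ (Copeland)\\
Kemeny & $m^{O(m!^6)}$ & & $m^{O(m^2)}$ & $2^{m^{2-\varepsilon}}$\\
\bottomrule
\end{tabular}
\caption{Dependence of the run time on the number of candidates.}
\end{table}

Theorem~\ref{thm:main} follows from a result on integer programming. A \emph{multiple-choice IP} has $n$ \emph{bricks}. Brick $v$ has a nonempty set $S_v\subseteq\{-\Delta,\dots,\Delta\}^d$ of \emph{options} with integer costs $w_v(a)$, where $\Delta\ge2$. Given $Q\in\{-\Delta,\dots,\Delta\}^{r\times d}$ and $\beta\in\Z^r$, the task is
\begin{equation}\label{eq:ip}
\min\Big\{\sum_v w_v(x_v)\ \Big|\ x_v\in S_v\text{ for all }v,\quad Q\sum_v x_v\le\beta\Big\}.
\end{equation}
We may assume $\|\beta\|_\infty\le nd\Delta^2+1$.

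\begin{theorem}\label{thm:ip}
Problem~\eqref{eq:ip} can be solved with probability at least $2/3$ in time $(d\Delta)^{O(d)}\cdot n\cdot(r\log(nw_{\max}))^{O(1)}$. A returned solution is always feasible.
\end{theorem}

The number $r$ of inequalities enters only polynomially, which is what allows us to handle the Kemeny rule.

\paragraph{Applications of Theorem~\ref{thm:ip}.}
\begin{corollary}\label{cor:ilp}
The following problems have randomized algorithms with the stated run times.
\begin{enumerate}
\item $\min\{wx\mid Ax=b,\ l\le x\le u,\ x\in\Z^n\}$ with $A\in\{-\Delta,\dots,\Delta\}^{d\times n}$ and finite bounds: $(d\Delta)^{O(d)}|I|^{O(1)}$.
\item \textsc{Closest String} with $k$ strings, and \textsc{Weighted Set Multicover} with $k$ elements: $k^{O(k)}|I|^{O(1)}$.
\end{enumerate}
\end{corollary}
The first item refutes the ILP Hypothesis for randomized algorithms. The second improves the bound $k^{O(k^2)}$ of~\cite{KKM20}.

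\subsection{Our Approach}
We keep a list of assignments, one of which differs from the optimum $x^*$ in at most $K$ bricks, and we halve $K$ in every round. To get closer, we guess $x^*$ on a sparse random sample of bricks and predict the other bricks from it. This multiplies the list size by roughly $(d\Delta)^{O(d)}$. Repeating it unchecked would give at best a quadratic exponent, so the list has to be pruned.

On a fresh sample, $x^*$ usually cannot be improved even if every brick may be used polynomially many times (Lemma~\ref{lem:smooth}). Such improvements can be detected approximately (Lemma~\ref{lem:test}). The central step shows that few nearly feasible assignments with different values on the sample pass this test. Every large family of them contains a subfamily whose members can be recombined so that one becomes cheaper (Lemmas~\ref{lem:closed} and~\ref{lem:recombine}).

Several ingredients are borrowed. The prediction step is the halving algorithm~\cite{Lit} with a standard online-to-batch conversion~\cite{HW}. The test combines a scale-by-scale dynamic program in the spirit of~\cite{JR} with the grouping trick from bin packing~\cite{FL}. Pigeonholing on subset sums is used as in~\cite{ES}. Averaging points of one residue class is a classical device in integer programming; see~\cite{DER}. The reduction to near-linear time uses augmentation~\cite{HOR} and the Steinitz lemma as in~\cite{EW}.

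\subsection{Related Work}
Without upper bounds on the variables, the dependence $(d\Delta)^{O(d)}$ was known~\cite{EW,JR}. The closest result for bounded variables is due to Chen, Mao and Zhang~\cite{CMZ}. For every fixed $d$ and $\varepsilon$, they obtain the dependence $O_{d,\varepsilon}(\Delta^{2d+\varepsilon})$ deterministically, using generalized arithmetic progressions. Their exponent of $\Delta$ is sharper than ours. Their hidden factor depends on $d$, however, so their theorem does not address our regime, in which $d$ grows and $\Delta$ is small.

Other algorithms with an exponent linear in $d$ put the number of distinct variables or bricks into the base~\cite{RW,JOS}. That number is exponential in $m$ for bribery. General constraints on a low-dimensional image were studied by Dadush et al.~\cite{DLRV}, with dependence $n^d(d\Delta)^{O(d^2)}$. Dhar, Randolph and W\k{e}grzycki~\cite{DRW} study polyhedral constraints on the image in a setting where optimal solutions have small support.

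\paragraph{Organization.}
Sect.~\ref{sec:problems} defines the voting problems, and Sect.~\ref{sec:ip} proves Theorem~\ref{thm:ip}. We apply it to bribery in Sect.~\ref{sec:voting}, give the lower bounds in Sect.~\ref{sec:lower}, and list open problems in Sect.~\ref{sec:open}.

\section{Voting and Bribing Problems}\label{sec:problems}
We use the model of~\cite{KKM18}.

\medskip\noindent\textbf{Elections and actions.}
Every voter has a linear order on $C$ and an approval count in $\{0,\dots,m\}$, and is either active or latent. Only active voters are counted. A \emph{swap} exchanges two adjacent candidates in an order, so changing an order costs the sum of the voter's swap prices over the inverted pairs. A \emph{push action} changes the approval count, and a \emph{control change} activates or deactivates a voter. A voter affected by a swap or push action also charges a one-time \emph{influence cost}. Prices are integers, possibly negative, or $\infty$. \MB{} asks for actions of minimum total cost after which $c^\star$ is a winner.

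\medskip\noindent\textbf{Voting rules.}
Let $v(c,c')$ be the number of active voters who prefer $c$ to $c'$.
\begin{itemize}
\item A \emph{scoring protocol} gives $s_i$ points for position $i$, where $s_1\ge\dots\ge s_m\ge0$ are integers. It is \emph{natural} if $s_1\le m$. Borda has $s_i=m-i$. \emph{SP-AV} gives one point to every approved candidate. The highest total wins.
\item \emph{Bucklin} takes the least $k$ for which some candidate is among the top $k$ of a strict majority, and elects the candidates most often among the top $k$. \emph{Fallback} does the same with approved candidates only, and uses SP-AV if no such $k$ exists.
\item \emph{Maximin} elects the candidates maximizing $\min_{c'\ne c}v(c,c')$.
\item A \emph{C1 rule} depends only on the signs of the margins $M(c,c')=v(c,c')-v(c',c)$. We assume that its winners can be computed from the signs in time $m^{O(m^2)}$. An example is Copeland$^\alpha$, which awards one point per pairwise victory and $\alpha$ per tie.
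\item \emph{Kemeny} elects the top candidates of the rankings $\succ$ that maximize $\sum_{c\succ c'}v(c,c')$.
\end{itemize}

\section{Multiple-Choice Integer Programming}\label{sec:ip}

\subsection{Notation and tools}
We write $\|\cdot\|$ for the maximum norm and $Q_\nu$ for a row of $Q$. A \emph{choice} is a tuple $y$ with $y_v\in S_v$ for all $v$. Put $\Sigma y=\sum_v y_v$ and $\Sigma_Ry=\sum_{v\in R}y_v$. The \emph{slack} of $y$ is $\sigma(y)=\beta-Q\Sigma y$, and $\dist(y,y')$ is the number of bricks in which $y$ and $y'$ differ.

A \emph{move} at $y$ is a pair $(v,a)$ with $a\in S_v$. Its vector is $a-y_v$ and its cost is $w_v(a)-w_v(y_v)$. It is \emph{null} if $a=y_v$. For a multiset $g$ of moves, $\Sigma g$ and $w(g)$ are the total vector and the total cost. The \emph{load} of $g$ is the largest number of its moves on one brick.

\medskip\noindent\textbf{Parameters.}
Let $\lambda=\max\{d,\Delta,\lceil\log_2n\rceil,\lambda_0\}$ for a large absolute constant $\lambda_0$, and set
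\begin{gather*}
T=3\lambda^2,\qquad \ell=2T,\qquad \phi=2T^4,\qquad \kappa=2\ell\phi+1,\qquad \rho=\kappa^2\lambda^5,\qquad j=\ell\kappa,\\
J=\lambda^{16}j,\qquad D=2J^3\lambda^4,\qquad P=5jD\lambda^2,\qquad L=4P\lambda^4.
\end{gather*}
Call a number \emph{small} if it is bounded by a fixed polynomial in $\lambda$. Only finitely many such polynomials occur, and none depends on $\lambda_0$. We choose $\lambda_0$ so large that $\lambda$ exceeds the constants below and every small number $f$ that occurs satisfies $f\le2^{\lambda-1}$. In particular, $f^d\le2^{\lambda^2}$. Since $(\ln n)^k\le k!\,n$ for all $k$, we have $\lambda^{O(d)}\le(d\Delta)^{O(d)}n$.

\medskip\noindent\textbf{Generic costs.}
Number the pairs $(v,a)$ from $1$ to $n'$. Multiply all costs by $(2j+1)^{n'+1}$ and add $(2j+1)^i$ to the cost of the $i$-th pair. An optimum for the new costs is optimal for the old ones. Moreover,
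\begin{equation}\label{eq:generic}
w(g)\neq0\quad\text{whenever $g$ has load at most $j$ and contains a non-null move,}
\end{equation}
because $w(g)$ is a nontrivial combination of the new costs with integer coefficients in $[-j,j]$. Until Sect.~\ref{sec:proofip} we use these costs. In the analysis we assume that the instance is feasible, and we denote its unique optimum by $x^*$.

\begin{proposition}[Shapley--Folkman, see~\cite{Starr}]\label{prop:sf}
Let $X_1,\dots,X_n\subseteq\mathbb R^k$ be finite sets of diameter at most $\delta$. Every point of $\sum_i\operatorname{conv}X_i$ is within distance $k\delta$ of a point of $\sum_iX_i$.
\end{proposition}

\begin{lemma}\label{lem:equal}
Let $k,W,s,\pi$ be positive integers with $(2sW+1)^k\le2^s$. Every list of at least $2\pi s^2$ vectors in $\{-W,\dots,W\}^k$ has $\pi$ disjoint nonempty sublists of length at most $s$ with the same sum.
\end{lemma}
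\begin{proof}
Assume $\pi\ge2$. There are at least $(2\pi s)^s$ index sets of size $s$, so at least $(\pi s)^s>s!(\pi-1)^s$ of them have the same sum. By the sunflower lemma~\cite{ER}, some $\pi$ of these sets have all their pairwise intersections equal. Remove this common intersection from each of them.
\end{proof}

\subsection{Improvements}
\begin{definition}
Let $R$ be a set of bricks, $i\ge1$, and $\sigma\in\mathbb Q^r_{\ge0}$. An \emph{$(i,\sigma)$-improvement of $y$ on $R$} is a multiset $g$ of moves at $y$ on bricks of $R$ that has load at most $i$ and satisfies $w(g)<0$ and $Q\Sigma g\le\sigma$.
\end{definition}

An improvement of load greater than one cannot be applied, and $x^*$ may have one. It cannot have many disjoint ones.

\begin{lemma}\label{lem:smooth}
There are no $D$ pairwise disjoint sets of bricks on each of which $x^*$ has a $(J,\sigma(x^*)/D)$-improvement.
\end{lemma}
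\begin{proof}
Suppose that $g_1,\dots,g_D$ are such improvements on $R_1,\dots,R_D$. Add null moves so that $g_i$ has exactly $J$ moves on each brick of $R_i$. For $v\in R_i$, list their vectors as a point of $\Z^{Jd}$, and let $X_v$ consist of the $J$ cyclic shifts of this list. The averages of the shifts add up to $(\Sigma g_i/J,\dots,\Sigma g_i/J)$. By Proposition~\ref{prop:sf}, $g_i$ splits into multisets $g_{i,b}$, $b\in\Z/J\Z$, of load at most one such that the integer vectors
\[
\delta_{i,b}=J\,\Sigma g_{i,b}-\Sigma g_i
\]
have norm at most $4J^2\lambda^2$. Note that $\sum_b\delta_{i,b}=0$.

Apply Lemma~\ref{lem:equal} to the $D$ tuples $(\delta_{i,b})_b\in\Z^{Jd}$, with $\pi=J$ and $s=J\lambda^2$. We get disjoint nonempty index sets $I_a$, $a\in\Z/J\Z$, such that $\sum_{i\in I_a}\delta_{i,b}=\delta_b$ does not depend on $a$. Let $I'$ be their union. For $\tau\in\Z/J\Z$, let $G_\tau$ be the union of the $g_{i,a+\tau}$ over all $a$ and all $i\in I_a$. Then $G_\tau$ has load at most one, and
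\[
J\,\Sigma G_\tau=\sum_{i\in I'}\Sigma g_i+\sum_a\delta_{a+\tau}=\sum_{i\in I'}\Sigma g_i .
\]
Hence $Q\Sigma G_\tau\le\sigma(x^*)$, so applying $G_\tau$ to $x^*$ gives a feasible choice. As $\sum_\tau w(G_\tau)=\sum_{i\in I'}w(g_i)<0$, one of these choices is cheaper than $x^*$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:test}
There is a deterministic test that, given $y$, $R$ and $\sigma\ge0$, runs in time $\lambda^{O(d)}|I|^{O(1)}$ and behaves as follows. It rejects if $y$ has a $(j,\sigma)$-improvement on $R$, and it accepts if $y$ has no $(J,\sigma)$-improvement on $R$.
\end{lemma}
\begin{proof}
Let $s=\lambda^2$, $S=\lambda^8$ and $k=d+1$. Let $H$ be minimal with $k^H>jn$, so that $H\le2\lambda$. The \emph{levels} are $a=0,\dots,H-1$. A \emph{bundle} is a multiset of at most $s$ moves at $y$ on $R$.

For each $z\in\Z^d$ with $\|z\|\le2\lambda s$, construct bundles $B_1(z),B_2(z),\dots$ greedily: $B_i(z)$ is a cheapest bundle with vector $z$ that shares no brick with the earlier ones. Each is found by dynamic programming over partial sums, and their costs are nondecreasing. Put
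\[
n_a=\lceil k^a/(sj)\rceil,\qquad f_a(z)=w(B_{n_a}(z)),\qquad F_a(z)=\min_{z_1+\dots+z_S=z}\ \sum_{i=1}^S f_a(z_i),
\]
where $f_a(z)=\infty$ if the bundle does not exist. The empty bundle shows that $f_a(0)\le0$. A \emph{digit} of level $a$ is a vector $z$ with $F_a(z)<\infty$, and $F_a(z)$ is its cost. Every digit satisfies $\|z\|\le2\lambda^{11}$ and $\|Qz\|\le E:=2\lambda^{13}$. All these values can be computed within the time bound.

\medskip\noindent\textbf{From an improvement to digits.}
We claim that a $(j,\sigma)$-improvement $g$ yields digits $z_0,\dots,z_{H-1}$ with
\begin{equation}\label{eq:digits}
Q\sum_ak^az_a\le\sigma\qquad\text{and}\qquad\sum_ak^aF_a(z_a)<0 .
\end{equation}
For $b=H,H-1,\dots,1$, do the following as long as at least $2k^bs^2$ moves of $g$ remain: use Lemma~\ref{lem:equal} to remove a \emph{group} of $k^b-1$ nonempty bundles with a common vector. Phase $b$ starts with fewer than $2k^{b+1}s^2$ moves, so it creates at most $4ks^2$ groups. Fewer than $2ks^2$ moves are left at the end.

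Consider a group of phase $b$ with vector $z$, sort its bundles by cost, and let $a<b$. The first $n_a-1$ greedy bundles for $z$ use fewer than $k^a/j$ bricks. These bricks meet fewer than $k^a$ bundles of the group. So one of its $k^a$ cheapest bundles is available in step $n_a$, and the bundle of rank $k^a$ costs at least $f_a(z)$. We represent the $(k-1)k^a$ bundles of ranks $k^a,\dots,k^{a+1}-1$ by $k-1$ copies of $z$ on level $a$. A leftover move with vector $z$ costs at least $f_0(z)$, and we represent it by one copy of $z$ on level $0$.

Each level receives at most $4k(k-1)s^2H+2ks^2\le S$ vectors. Pad them with zero vectors and let $z_a$ be their sum. Then $\sum_ak^az_a=\Sigma g$ and $\sum_ak^aF_a(z_a)\le w(g)$, which proves the claim.

\medskip\noindent\textbf{From digits to an improvement.}
Suppose we are given $k^a$ digits of each level $a$, not necessarily equal. We claim that some multiset of moves of load at most $J$ has the same total vector and no larger total cost. On level $a$ we must provide $Sk^a$ bundles, each with a prescribed vector $z$ and of cost at most $f_a(z)$. Choose them one at a time, and call a brick \emph{full} once it occurs in $2Ss^2j$ bundles chosen on this level. At most $k^a/(2sj)<n_a$ bricks become full, so one of $B_1(z),\dots,B_{n_a}(z)$ avoids all full bricks. The total load is at most $H\cdot2Ss^3j\le J$.

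\medskip\noindent\textbf{Searching for digits.}
The only \emph{state} of level $H$ is $(0,0)\in\Z^d\times\Z$. A state of level $a<H$ is a sum of $k$ states of level $a+1$ and of a pair $(z,F_a(z))$ for a digit $z$. Call a state $(u,\gamma)$ of level $a$ \emph{good} if there are digits $z_0,\dots,z_{a-1}$ with
\[
Q\Big(k^au+\sum_{b<a}k^bz_b\Big)\le\sigma\qquad\text{and}\qquad k^a\gamma+\sum_{b<a}k^bF_b(z_b)<0 .
\]
By the first claim, the state of level $H$ is good if a $(j,\sigma)$-improvement exists. By the second, a good state of level $0$ certifies a $(J,\sigma)$-improvement. We compute $\lambda^{O(d)}$ states per level and reject if a computed state of level $0$ is good. It remains to compute them so that goodness passes from level $a+1$ to level $a$.

Discard the states of level $a+1$ that violate $Qu\le k^{-(a+1)}\sigma+E$, since they are not good. Partition the rest by the residue of $u$ modulo $2kE$. Scan each class by increasing $\gamma$, and select a state if its $u$ is not in the affine hull of the earlier ones. At most $k$ states $(u_1,\gamma_1),(u_2,\gamma_2),\dots$ are selected. For every $i$, add up the first $i$ selected states and $k-i$ more copies of the first one. Adding every possible pair $(z,F_a(z))$ to these sums gives our states of level $a$.

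Let $(u,\gamma)$ be a good state of the class, with digits $z_0,\dots,z_a$. Let $i$ be the number of states selected up to and including its turn, and write the corresponding sum as $(k\bar u,k\bar\gamma)$. Then $\bar\gamma\le\gamma$, and $u$ is in the affine hull of $u_1,\dots,u_i$. Consider a row $Q_\nu$. If $Q_\nu u_1=\dots=Q_\nu u_i$, then $Q_\nu\bar u=Q_\nu u$. Otherwise two of these numbers differ by at least $2kE$, and so $Q_\nu\bar u\le k^{-(a+1)}\sigma_\nu-E$. In both cases
\[
Q_\nu\Big(k^{a+1}\bar u+\sum_{b\le a}k^bz_b\Big)\le\sigma_\nu .
\]
Thus the computed state $(k\bar u+z_a,\ k\bar\gamma+F_a(z_a))$ is good.
\end{proof}

\subsection{Balanced families}
Fix $p\in(0,1)$ and a set $R$ of bricks. For a choice $y$, put
\[
t(y)=\lfloor p\,\Sigma y\rfloor\qquad\text{and}\qquad u(y)=\kappa\,(\Sigma_Ry-t(y)).
\]
If $R$ is a random sample of rate $p$, then $u(y)$ is the scaled sampling error, and it can be large. We show that differences of sampling errors are close to signed sums of sampled moves.

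\begin{definition}
A pair $(y,y')$ is \emph{balanced} if there is $\theta\in\{-1,0,1\}^R$ such that the vectors
\[
e(y,y')=\sum_{v\in R}\theta_v(y'_v-y_v)\qquad\text{and}\qquad\epsilon(y,y')=u(y')-u(y)-e(y,y')
\]
satisfy $\|\epsilon(y,y')\|\le\rho$. We fix one such $\theta$ for each balanced pair. A family of choices is \emph{balanced} if all its pairs are balanced and its members have distinct restrictions to $R$.
\end{definition}

\begin{lemma}\label{lem:balanced}
If $R$ contains each brick independently with probability $p$, then a fixed pair $(y,y')$ is balanced with probability at least $1-2^{-\lambda^3}$.
\end{lemma}
\begin{proof}
Let $a_v=y'_v-y_v$ and $\xi=\sum_{v\in R}a_v-p\sum_va_v$. Fix $z\in\mathbb R^d$ with $\|z\|_1\le1$. Put $\eta=1/(8\kappa\lambda)$, $b_v=z\cdot a_v$ and $X_v=\eta(b_v-|b_v|/\kappa)$. Since $|b_v|\le2\lambda$, we have $|X_v|\le1$ and $X_v^2\le\eta|b_v|/\kappa$. Hence $\exp(X_v)-1\le X_v+X_v^2\le\eta b_v$, and
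\[
\mathbb E\exp\Big(\sum_{v\in R}X_v\Big)\le\exp\Big(p\eta\sum_vb_v\Big).
\]
By Markov's inequality, with probability at least $1-\exp(-2\lambda^3)$,
\[
z\cdot\xi-\frac1\kappa\sum_{v\in R}|z\cdot a_v|\le16\kappa\lambda^4 .
\]
Take a union bound over the at most $2^{2\lambda^2}$ vectors $z$ whose entries are multiples of $1/(4n\lambda^2)$. Rounding any other $z$ towards zero to such a vector changes the left side by at most $1$. So with probability at least $1-2^{-\lambda^3}$,
\[
z\cdot\kappa\xi\le\sum_{v\in R}|z\cdot a_v|+17\kappa^2\lambda^4\|z\|_1\qquad\text{for all }z\in\mathbb R^d .
\]
The right side is the support function of the sum of the segments $[-a_v,a_v]$, $v\in R$, and a cube. Thus $\kappa\xi$ is within distance $17\kappa^2\lambda^4$ of the sum of these segments. By Proposition~\ref{prop:sf}, it is within distance $17\kappa^2\lambda^4+4\lambda^2$ of some $\sum_{v\in R}\theta_va_v$ with $\theta_v=\pm1$. Finally, $\|u(y')-u(y)-\kappa\xi\|\le\kappa$.
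\end{proof}

For a nonempty balanced family $\G$, let $N(\G)=\{\pm e(y,y')\mid y,y'\in\G\}$. This set is symmetric and contains $0$. Write $kN$ for the set of sums of $k$ elements of $N$. For small $k$ we have
\begin{equation}\label{eq:growth}
|kN(\G)|\le(4kn\lambda+1)^d\le2^{2\lambda^2}<2^T .
\end{equation}
In particular, every sequence of $T$ vectors of $N(\G)$ has two different subsequences with the same sum. Call $\G$ \emph{closed} if $|\G|\ge2$ and $u(y')-u(y)\in\phi N(\G)$ for all $y,y'\in\G$.

\begin{lemma}\label{lem:closed}
Every balanced family $\F$ with more than $3(2T\rho+1)^d$ members has a closed subfamily.
\end{lemma}
\begin{proof}
Suppose that $\F$ has no closed subfamily. Let $\emptyset\ne\G\subseteq\F$ and $N=N(\G)$. As $(1+1/T)^{T^2}\ge2^T$, the bound~\eqref{eq:growth} gives an integer $0\le k\le T^3$ with
\begin{equation}\label{eq:slow}
|(k+T)N|\le(1+1/T)\,|kN| .
\end{equation}
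The \emph{children} of $\G$ are the nonempty sets $\G_h=\{y\in\G\mid u(y)\in h+kN\}$ for $h\in\Z^d$. Every member of $\G$ lies in $\G_h$ for exactly $|kN|$ values of $h$.

\medskip\noindent\textbf{Depth.}
If a child $\G'$ of $\G$ has at least two members, then $N(\G)\not\subseteq TN(\G')$. Otherwise all differences $u(y')-u(y)$ within $\G'$ would lie in $2kN(\G)\subseteq\phi N(\G')$, and $\G'$ would be closed.

Suppose that $\F=\G^0,\G^1,\dots,\G^T$ is a chain of children with $|\G^T|\ge2$. Pick $a_i\in N(\G^{i-1})\setminus TN(\G^i)$ for $i=1,\dots,T$. Two different subsequences of $a_1,\dots,a_T$ have the same sum. If $i$ is the first index at which they differ, then $a_i$ is a signed sum of later vectors. These all lie in $N(\G^i)$, a contradiction. So all descendants of $\F$ in generation $T$ are singletons.

\medskip\noindent\textbf{Counting.}
For $y\in\G$, let $Z_\tau(\G,y)$ be the set of all sums $\sum_{i=1}^\tau\epsilon(y_{i-1},y_i)$ with $y_0=y$ and $y_1,\dots,y_\tau\in\G$. We show by induction on $\tau\le T$ that, if all descendants of $\G$ in generation $\tau$ are singletons, then
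\begin{equation}\label{eq:count}
|\G|\le(1+1/T)^\tau\,|Z_\tau(\G,y)|\qquad\text{for every }y\in\G .
\end{equation}
For $\tau=0$ both sides equal $1$. For $\tau\ge1$, pick a member $y^h$ of every child $\G_h$. Map each pair $(h,\zeta')$ with $\zeta'\in Z_{\tau-1}(\G_h,y^h)$ to $(h,\zeta)$, where $\zeta=\epsilon(y,y^h)+\zeta'\in Z_\tau(\G,y)$. This map is injective.

The sequence defining $\zeta$ starts at $y$ and ends at some $x\in\G_h$. Summing the identity $u(y_i)-u(y_{i-1})=\epsilon(y_{i-1},y_i)+e(y_{i-1},y_i)$ along it gives $u(x)\in u(y)+\zeta+TN$. Since $h\in u(x)+kN$, we obtain $h\in u(y)+\zeta+(k+T)N$. So each $\zeta$ occurs with at most $|(k+T)N|$ values of $h$. By induction,
\[
|kN|\cdot|\G|=\sum_h|\G_h|\le(1+1/T)^{\tau-1}\sum_h|Z_{\tau-1}(\G_h,y^h)|\le(1+1/T)^{\tau-1}\,|(k+T)N|\cdot|Z_\tau(\G,y)| .
\]
Together with~\eqref{eq:slow}, this proves~\eqref{eq:count}. All vectors of $Z_T(\F,y)$ are integral and have norm at most $T\rho$. Hence $|\F|\le3(2T\rho+1)^d$, a contradiction.
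\end{proof}

\begin{lemma}\label{lem:recombine}
Let $\G$ be closed. There are $y^1,\dots,y^\ell\in\G$, an index $i$, and a multiset $g$ of moves at $y^i$ on $R$ of load at most $j$ such that
\[
w(g)<0\qquad\text{and}\qquad\Sigma g=\kappa\sum_{i'=1}^\ell\big(t(y^{i'})-t(y^i)\big).
\]
\end{lemma}
\begin{proof}
Take a maximal sequence $e_1,\dots,e_B$ of vectors $e(y,y')$, with $y,y'\in\G$, whose subsequences have distinct sums. Then $B<T$. By maximality, every vector of $N(\G)$ is a combination of $e_1,\dots,e_B$ with coefficients in $\{-1,0,1\}$. Choose $y^1,\dots,y^\ell\in\G$, not all equal, with $e_b=e(y^{2b-1},y^{2b})$ for $b\le B$. Let $\theta^b$ be the sign vector of this pair.

Since $\G$ is closed, $u(y^i)-u(y^1)=\sum_b\alpha'_{ib}e_b$ with integers $|\alpha'_{ib}|\le\phi$. Put $\alpha_{ib}=\ell\alpha'_{ib}-\sum_{i'}\alpha'_{i'b}$. Then
\[
|\alpha_{ib}|\le2\ell\phi<\kappa,\qquad\sum_i\alpha_{ib}=0,\qquad\sum_b\alpha_{ib}e_b=\ell u(y^i)-\sum_{i'}u(y^{i'}).
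\]
For each $i$ we define a multiset $g_i$ of moves at $y^i$. For every $v\in R$ and every $i'$, include the move $(v,y^{i'}_v)$ with multiplicity
\[
\kappa+\alpha_{ib}\theta^b_v\ \text{ if }i'=2b\le2B,\qquad\kappa-\alpha_{ib}\theta^b_v\ \text{ if }i'=2b-1\le2B,\qquad\kappa\ \text{ if }i'>2B .
\]
These multiplicities are positive, and on each brick they add up to $\ell\kappa=j$. By the definition of $u$,
\[
\Sigma g_i=\kappa\sum_{i'}\Sigma_Ry^{i'}+\sum_b\alpha_{ib}e_b-\ell\kappa\,\Sigma_Ry^i=\kappa\sum_{i'}\big(t(y^{i'})-t(y^i)\big).
\]
For fixed $v$ and $i'$, the multiplicities add up to $\ell\kappa$ over all $i$. Therefore $\sum_iw(g_i)=0$. The $y^{i'}$ do not all agree on $R$, so every $g_i$ contains a non-null move. By~\eqref{eq:generic}, no $w(g_i)$ is zero, and hence one is negative.
\end{proof}

\subsection{Expanding and pruning a list}
For a choice $y$ and a set $W$ of bricks, consider the assignments of options to $W$ that differ from $y$ in at most $12L$ bricks. Let $\HH_y(W)$ contain the cheapest such assignment for every attainable sum. Then $|\HH_y(W)|\le(48L\lambda+1)^d\le2^{\lambda^2}$. Dynamic programming over the number of changes and their total vector computes this set in time $\lambda^{O(d)}|I|^{O(1)}$. If the restriction $x^*|_W$ differs from $y$ in at most $12L$ bricks, then it belongs to $\HH_y(W)$, because $x^*$ is the unique optimum.

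\begin{lemma}\label{lem:expand}
Given $y$ and $1\le K\le n$, we can compute at most $(48L\lambda+1)^d$ choices in time $\lambda^{O(d)}|I|^{O(1)}$ with the following property. If $\dist(y,x^*)\le K$, then with probability at least $1-3\lambda^{-2}$ one of them is within distance $K/(4P)$ of $x^*$.
\end{lemma}
\begin{proof}
Let $M=\lceil Ln/K\rceil$. Draw bricks $v_1,\dots,v_{M-1}$ and an index $\tau\in\{1,\dots,M\}$ independently and uniformly, and let $W=\{v_1,\dots,v_{M-1}\}$. For each $\chi\in\HH_y(W)$ we output one choice. To set brick $v$, consider the members of $\HH_y(W\cup\{v\})$ that agree with $\chi$ on $v_1,\dots,v_{\tau-1}$, and take their most frequent option at $v$. Ties and empty sets are resolved by a fixed order on $S_v$.

We analyze this rule for $\chi=x^*|_W$ and a uniformly random brick $v$. Insert $v$ into the sequence at position $\tau$. The result is a uniform sequence of $M$ bricks that is independent of $\tau$. The number of its positions at which $y$ and $x^*$ differ is binomial with mean at most $2L$. By the Chernoff bound, it exceeds $12L$ with probability at most $2^{-12L}$.

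Fix a sequence for which this does not happen, and let $W'$ be its set of bricks. Then $x^*|_{W'}\in\HH_y(W')$. Go through the sequence, and at each position take the plurality vote of the members of $\HH_y(W')$ that agree with $x^*$ on all earlier positions. Every wrong vote removes at least half of these members and never removes $x^*|_{W'}$. So at most $\lambda^2$ votes are wrong. Our rule is the vote at position $\tau$, and thus it errs with probability at most $\lambda^2/M$.

The expected number of wrong bricks is therefore at most $n(\lambda^2/M+2^{-12L})\le2K\lambda^2/L=K/(2P\lambda^2)$. The claim follows from Markov's inequality, since $x^*|_W\in\HH_y(W)$ with probability at least $1-2^{-12L}$.
\end{proof}

\begin{lemma}\label{lem:prune}
Given an integer $1\le K\le n$ and a list of at most $2^{\lambda^2}$ choices, we can compute a sublist of at most $\Lambda:=3\big(4\lambda^2(2T\rho+1)\big)^d$ choices, spending time $\lambda^{O(d)}|I|^{O(1)}$ per list member, with the following property. If the list contains some $y^\circ$ with $\dist(y^\circ,x^*)\le K$, then with probability at least $1-4\lambda^{-2}$ the sublist contains a choice within distance $PK$ of $x^*$.
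\end{lemma}
\begin{proof}
Let $p=1/(2jDK)$. Color the bricks independently and uniformly with $1/p$ colors, and let $R$ be the first color class. Put $\sigma^+(y)=\max\{0,\sigma(y)-2\lambda^3K\}$, entrywise. Proceed as follows.
\begin{enumerate}
\item Discard $y$ if some entry of $\sigma(y)$ is below $-2\lambda^3K$.
\item Discard $y$ if the test of Lemma~\ref{lem:test} rejects $(y,R,\sigma^+(y)/D)$.
\item Among the remaining choices, keep one for each restriction to $R$.
\item If more than $\Lambda$ choices remain, return the empty list.
\end{enumerate}

\noindent\textbf{A close choice survives Steps 1--3.}
Changing one brick changes each slack by at most $2\lambda^3$. So $y^\circ$ passes Step~1, and $\sigma^+(y^\circ)\le\sigma(x^*)$. With probability at least $1-pK$, the choices $y^\circ$ and $x^*$ agree on $R$. The color classes are disjoint and identically distributed. By Lemma~\ref{lem:smooth}, $x^*$ therefore has a $(J,\sigma(x^*)/D)$-improvement on $R$ with probability less than $pD$. Both $pK$ and $pD$ are below $\lambda^{-2}$, and outside these two failure events $y^\circ$ passes Step~2.

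A choice at distance more than $2\lambda^2/p$ from $y^\circ$ agrees with it on $R$ with probability at most $\exp(-2\lambda^2)$. So except with probability $\lambda^{-2}$, the representative of $y^\circ$ kept in Step~3 is within distance $K+2\lambda^2/p\le PK$ of $x^*$.

\medskip\noindent\textbf{Few choices remain.}
By Lemma~\ref{lem:balanced}, all pairs from the list are balanced except with probability $2^{2\lambda^2-\lambda^3}\le\lambda^{-2}$. Assume they are, and suppose that more than $\Lambda$ choices remain after Step~3. Then more than $3(2T\rho+1)^d$ of them have the same residue $t(y)\bmod4\lambda^2$. They form a balanced family. For two of its members $y,y'$ and any row $Q_\nu$, Step~1 and the inequality $2p\lambda^3K\le1$ give
\[
Q_\nu\big(t(y')-t(y)\big)\le p\big(\sigma_\nu(y)-\sigma_\nu(y')\big)+\lambda^2\le p\,\sigma^+_\nu(y)+2\lambda^2 .
\]
The left side is a multiple of $4\lambda^2$, so it is at most $2p\,\sigma_\nu^+(y)$.

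Lemmas~\ref{lem:closed} and~\ref{lem:recombine} now give a member $y^i$ and a multiset $g$ of moves at $y^i$ on $R$ with load at most $j$, negative cost, and
\[
Q\Sigma g\le2jp\,\sigma^+(y^i)\le\sigma^+(y^i)/D .
\]
Then $y^i$ would have been discarded in Step~2, a contradiction.
\end{proof}

\begin{proposition}\label{prop:poly}
Problem~\eqref{eq:ip} can be solved with probability at least $2/3$ in time $(d\Delta)^{O(d)}|I|^{O(1)}$. A returned solution is always feasible.
\end{proposition}
\begin{proof}
Start with $K=n$ and a list holding one arbitrary choice. The invariant is that the list has at most $\Lambda$ members, one of which is within distance $K$ of $x^*$.

While $K\ge4P$, replace every member by the output of Lemma~\ref{lem:expand}. The new list has at most $\Lambda(48L\lambda+1)^d\le2^{\lambda^2}$ members. Prune it by Lemma~\ref{lem:prune} with radius $K'=\lceil K/(4P)\rceil$. Since $PK'\le K/2$, we may replace $K$ by $\lfloor K/2\rfloor$. There are at most $\lambda$ rounds, so the invariant fails with probability at most $7/\lambda\le1/3$.

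Once $K<4P$, we have $x^*\in\HH_y(\{1,\dots,n\})$ for some member $y$. Return the cheapest feasible choice in these sets, or report infeasibility if there is none. The run time is $\lambda^{O(d)}|I|^{O(1)}\le(d\Delta)^{O(d)}|I|^{O(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ip}}\label{sec:proofip}
It remains to make the dependence on $n$ near-linear. We return to the original costs. Let $\mu=16d^2\Delta^2$ and $G=2\mu^d$.

\begin{lemma}\label{lem:step}
If $x$ is feasible and $x'$ is optimal, then some feasible choice within distance $G$ of $x$ is cheaper than $x$ by at least a $1/n$ fraction of the cost difference between $x$ and $x'$.
\end{lemma}
\begin{proof}
Consider the $M$ non-null moves leading from $x$ to $x'$, with total vector $z$. We partition them into parts of size at most $G$ such that, for every row $Q_\nu$ and every part with vector $z'$, the number $Q_\nu z'$ lies between $0$ and $Q_\nu z$. Applying any one part to $x$ then gives a feasible choice, and the cheapest part proves the lemma.

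Suppose $M>G$. The Steinitz lemma~\cite{GS} says that vectors of norm at most $\delta$ with sum zero can be ordered so that all partial sums have norm at most $d\delta$. Apply it to the vectors of the moves, each shifted by $-z/M$. In the resulting order, the $i$-th partial sum of the moves is within $4d\Delta$ of $iz/M$.

Two of the partial sums with $0\le i\le\mu^d$ are congruent modulo $\mu$. The moves between them have vector $z'=\alpha z+\xi$ with $0<\alpha\le1/2$ and $|Q_\nu\xi|\le8d^2\Delta^2=\mu/2$. If $Q_\nu z'\ne0$, then $|Q_\nu z'|\ge\mu$. In that case $Q_\nu z'$ has the sign of $Q_\nu z$, and $|Q_\nu z'|\le2\alpha|Q_\nu z|\le|Q_\nu z|$. So both $Q_\nu z'$ and $Q_\nu(z-z')$ lie between $0$ and $Q_\nu z$. Split off these moves and repeat with the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ip}]
Take any choice. If it violates a row by more than $2nd\Delta^2$, the instance is infeasible. Otherwise add a coordinate that has coefficient $-1$ in every row. Add $2nd\Delta^2$ bricks, each offering the zero vector for free and the new unit vector at cost $2nw_{\max}+1$. We now know a feasible choice $x$. An optimum uses none of the new unit vectors if and only if the original instance is feasible. From here on, all parameters refer to the extended instance.

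For each vector $z$, mark the $G$ bricks that offer the cheapest moves at $x$ with vector $z$, or all such bricks if there are fewer. Consider at most $G$ moves on distinct bricks. If one of them is on an unmarked brick, it can be replaced by a move with the same vector and no larger cost on an unused marked brick. So the step of Lemma~\ref{lem:step} can be taken on marked bricks, of which there are $(d\Delta)^{O(d)}$.

Fix all other bricks, apply Proposition~\ref{prop:poly}, and replace $x$ by the result if it is cheaper. With one search tree for each vector $z$, an iteration takes time $(d\Delta)^{O(d)}(r\log(nw_{\max}))^{O(1)}$. It multiplies the expected gap to the optimum by at most $1-2/(3n)$. After $O(n\log(nw_{\max}))$ iterations the expected gap is below $1/3$. The gap is an integer, so it is then zero with probability at least $2/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ilp}]
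For the first item, compute an optimal vertex of the linear relaxation. If the integer program is feasible, it has an optimum within $\ell_1$-distance $d(2d\Delta+1)^d$ of this vertex~\cite{EW}. Restrict each variable accordingly and write it as a constant plus a sum of $(d\Delta)^{O(d)}$ binary variables. Each binary variable is a brick with two options, and each equation is a pair of inequalities.

For \textsc{Closest String}, each position is a brick whose options are the mismatch vectors in $\{0,1\}^k$ of the possible letters. For \textsc{Weighted Set Multicover}, each set is a brick whose options are zero and its incidence vector.
\end{proof}

\section{Near-Optimal Algorithms for Voting and Bribing}\label{sec:voting}

\subsection{General Setup}
We use one brick per voter. An \emph{outcome} for a voter consists of a final order, a final approval count, and a final status, active or latent. There are $2(m+1)\,m!$ outcomes. We compute the cost of each directly and omit those of infinite cost.

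Depending on the rule, we assign to each outcome a vector in $\Z^d$, which is zero if the voter ends up latent. If several outcomes have the same vector, we keep the cheapest. It remains to express the victory of $c^\star$ by inequalities in the sum of these vectors.

For some rules we first guess how $c^\star$ wins, and we return the cheapest solution over all guesses. Every returned solution is a valid bribery. Hence only the run for one correct guess has to succeed.

\subsection{Voting rules}
\noindent\textbf{(R1) Scoring protocols and SP-AV.}
The vector lists the points given to each candidate, so $d=m$ and $\Delta\le m$. We require that no total exceeds that of $c^\star$.

\medskip\noindent\textbf{(R2) Maximin.}
For every $c\ne c^\star$, guess an opponent $o(c)\ne c$ attaining its minimum. There are at most $m^m$ guesses. Use $2(m-1)$ coordinates, which sum to the numbers $v(c^\star,c)$ and $v(c,o(c))$. Require $v(c,o(c))\le v(c^\star,c')$ for all $c,c'\ne c^\star$.

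\medskip\noindent\textbf{(R3) Bucklin and fallback.}
Guess the winning round $k$. Use $2m+1$ coordinates, which sum to the number $z_0$ of active voters and to the numbers $z_c$ and $z'_c$ of voters who have $c$ among their top $k$ and top $k-1$, respectively. Require
\[
2z_{c^\star}\ge z_0+1,\qquad 2z'_c\le z_0,\qquad z_c\le z_{c^\star}\qquad(c\in C).
\]
For fallback, count only approved candidates. One more guess covers the case that no round succeeds. In it we take $k=m$ and require $2z_c\le z_0$ and $z_c\le z_{c^\star}$ for all $c$.

\medskip\noindent\textbf{(R4) C1 rules.}
Use $m(m-1)$ coordinates, which sum to the numbers $v(c,c')$. Guess the signs of all margins, among the at most $3^{m^2}$ patterns for which $c^\star$ wins. Each sign is enforced by one or two inequalities.

\medskip\noindent\textbf{(R5) Kemeny.}
Use the same coordinates, and guess an optimal ranking $\succ^*$ with $c^\star$ first. For each of the $m!$ rankings $\succ$, require
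\[
\sum_{c\succ c'}v(c,c')\le\sum_{c\succ^*c'}v(c,c').
\]
All coefficients lie in $\{-1,0,1\}$.

\medskip
In (R1)--(R3) we have $d,\Delta=O(m)$, $r=O(m^2)$, and $m^{O(m)}$ guesses. In (R4) and (R5) we have $d\le m^2$, $\Delta=2$, $r=m^{O(m)}$, and $2^{O(m^2)}$ guesses. Theorem~\ref{thm:ip} now yields Theorem~\ref{thm:main}. \qed

\medskip
Being a Condorcet winner is expressed by $m-1$ margins. So the first bound of Theorem~\ref{thm:main} also holds for \textsc{Dodgson Score} and \textsc{Young Score}.

\section{Lower Bounds}\label{sec:lower}
The standard reductions~\cite{GJS} turn a 3-SAT formula of size $N$ into a \textsc{Vertex Cover} instance of maximum degree three with $O(N)$ vertices. Let $E$ be its edge set and $k$ its budget. We reduce it to bribery with budget $k$, using $O(N)$ candidates for the first four rules of Theorem~\ref{thm:lower} and $N^{1/2+o(1)}$ candidates for the last two. This proves the theorem. Every action not mentioned below costs $k+1$.

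\subsection{Linearly many candidates}
\noindent\textbf{SP-AV and fallback.}
Take $c^\star$ and a candidate $y_e$ for every edge $e$. Each vertex is a voter who approves the candidates of its edges and can be deactivated at cost $1$. One more voter approves only $c^\star$, and four voters approve nobody. No candidate can have a majority, so the two rules coincide. The candidate $c^\star$ wins if and only if the deactivated voters cover all edges.

\medskip\noindent\textbf{A common gadget.}
For the other rules, assign a pair of candidates $x_e,y_e$ to each edge. Different edges get different pairs, and adjacent edges get disjoint pairs. Each vertex is a voter with influence cost $1$ who ranks $y_e$ immediately above $x_e$ for each incident edge $e$ and swaps these pairs for free. Call $e$ \emph{hit} if at least one voter swaps its pair. This raises $M(x_e,y_e)$ by $2$ or $4$.

By McGarvey's construction~\cite{McG}, polynomially many further voters let us prescribe all initial margins, provided they are polynomially bounded and have the same parity. Unspecified margins are zero. It suffices to ensure that $c^\star$ wins if and only if all edges are hit.

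\medskip\noindent\textbf{Borda.}
Let all $x_e,y_e$ be distinct and add a candidate $z$. Set $M(c^\star,z)=4$ and $M(y_e,z)=6$. Borda orders candidates by the sum of their margins. This sum is $4$ for $c^\star$, at most $4$ for $x_e$, and negative for $z$. For $y_e$ it is at most $4$ exactly when $e$ is hit.

\medskip\noindent\textbf{Maximin.}
Let all $x_e,y_e$ be distinct and add candidates $z,z'$. Set $M(z,c^\star)=M(c^\star,z')=M(z',z)=M(z,x_e)=2$. The worst margin of each of $c^\star,z,z',x_e$ is $-2$. That of $y_e$ is at most $-2$ if $e$ is hit, and $0$ otherwise.

\subsection{Fewer candidates for Copeland and Kemeny}
Ruzsa and Szemer\'edi~\cite{RS} construct a tripartite graph with parts $X,Y,Z$ of size $t$ that is a union of $t^{2-o(1)}$ edge-disjoint triangles and has no other triangle. Choose $t=N^{1/2+o(1)}$ so that there are more than $|E|+8t$ triangles. Every vertex lies in at most $t$ triangles, and every edge in $E$ is adjacent to at most four others. We can therefore greedily assign distinct triangles $(x_e,y_e,z_e)\in X\times Y\times Z$ to the edges so that the pairs $x_e,y_e$ fit the gadget.

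\medskip\noindent\textbf{Copeland.}
The candidates are $c^\star$, the members of $X\cup Y$, and $4t+1$ dummies that form a regular tournament. All initial margins are $\pm1$, so ties never arise. Let $y_e$ beat $x_e$, and orient the other pairs in $X\cup Y$ arbitrarily. Let $c^\star$ beat the dummies and lose to everyone else, and let the dummies beat $X$. Each $y\in Y$ beats just enough dummies to have exactly $4t+1$ victories outside the pairs $(y_e,x_e)$.

Then $c^\star$ has score $4t+1$, while the dummies and the members of $X$ always have score at most $4t$. The score of $y\in Y$ is $4t+1$ plus the number of edges $e$ with $y_e=y$ that are not hit.

\medskip\noindent\textbf{Kemeny.}
The candidates are $c^\star,a,b$ and the members of $X\cup Y\cup Z$. View positive margins as weighted arcs. A Kemeny ranking minimizes its \emph{loss}, the total weight of the arcs that it reverses. The arcs $y_e\to z_e$ and $z_e\to x_e$ have weight $2$, and the arc $x_e\to y_e$ appears when $e$ is hit. In addition there are \emph{heavy} arcs of weight $2|E|$:
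\[
c^\star\to a\to b\to c^\star,\qquad x\to a\ \ (x\in X),\qquad b\to z\ \ (z\in Z).
\]
A ranking with $c^\star$ first reverses $b\to c^\star$. It also reverses either a second heavy arc or all arcs $z_e\to x_e$. So its loss is at least $4|E|$, and the ranking $c^\star,X,Y,a,b,Z$ attains this value.

If all edges are hit, then every ranking loses at least $2|E|$ on the heavy triangle and at least $2$ on each triangle $x_ey_ez_e$. Hence $c^\star$ wins.

Suppose that $e$ is not hit. Since there are no other triangles, the arcs from $X$ to $Y$ and from $Y$ to $Z$ contain no path from $x_e$ to $z_e$. They thus remain acyclic after adding $z_e\to x_e$. Rank $b$ and $c^\star$ first, then $X\cup Y\cup Z$ in a topological order of these arcs, and $a$ last. The loss is at most $4|E|-2$, so $c^\star$ does not win. \qed

\section{Conclusions and open problems}\label{sec:open}
Under SH, the complexity of \MB{} in terms of $m$ is $2^{m^{1+o(1)}}$ for Borda, maximin, fallback and SP-AV, and $2^{m^{2+o(1)}}$ for Copeland and Kemeny. We have not proved a lower bound for Bucklin, and SH is too coarse to decide whether the factors $\log m$ in the exponents are needed.

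Our algorithm is randomized, and we do not know how to derandomize it, in particular Lemma~\ref{lem:expand}. For a scoring protocol that is not natural, (R1) gives the dependence $(ms_1)^{O(m)}$. We leave open whether a single-exponential dependence on $m$ can be combined with a polynomial dependence on $\log s_1$.

\end{document}
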